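\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Finite-Dimensional Solution Set for De Giorgi's Problem in Dimension Nine}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study entire solutions of the Allen--Cahn equation that increase from $-1$ to $1$ in a given direction. They are one-dimensional in dimensions up to eight, but not in dimension nine. We derive weighted a priori estimates which show that the difference of two solutions cannot concentrate near the singular line of the tangent cone at infinity. From these estimates we deduce that the set of all such solutions in $\R^9$ has finite Hausdorff dimension, and that finitely many point values determine each of them. In higher dimensions the dimension is finite for the solutions asymptotic to the cylinder over any regular strictly minimizing cone.
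\end{abstract}

\section{Introduction}

This paper deals with the size of the set of monotone entire solutions of the Allen--Cahn equation, the basic model of a diffuse interface between two phases. De Giorgi \cite{DG} conjectured that in dimensions up to eight these solutions depend on one variable only. This was proved in dimensions two and three in \cite{GG,AC}, and in dimensions up to eight by Savin \cite{Sav} for solutions that connect the two pure phases. In dimension nine del Pino, Kowalczyk and Wei \cite{PKW} constructed counterexamples whose interfaces follow large dilations of the minimal graph of \cite{BDG}; see also \cite{LWW} and the survey \cite{CW}. There remains the problem of describing all monotone solutions in this first nontrivial dimension. To our knowledge it was not known whether they depend on finitely or infinitely many parameters.

Seen from far away, the interface of a counterexample is a cylinder over a minimal cone, and it is singular along a whole line. Interior elliptic estimates give nothing near this line, and infinitely many degrees of freedom might be hidden there. We rule this out, and \textit{we prove that the solutions in $\R^9$ connecting the pure phases form a set of finite Hausdorff dimension} (Theorem \ref{main}). Nothing is assumed about symmetry, growth of the interface, or the cone at infinity.

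The closest earlier work concerns the sharp interface analog, that is, entire minimal graphs. Simon \cite{Si89} described their behavior at infinity when the cone has an isolated singularity; Lemma \ref{structure} below follows his argument. Y.~Wang \cite{YW} recently proved uniqueness of the graph asymptotic to the cylinder over the Simons cone, and reports a result of Du, Su, Wang, Yang and Zhao for Lawson cones. According to \cite{frame}, Halavati, Lihn and Spolaor have announced that all nonflat minimizing cones in $\R^8$ are quadratic; we do not use this. Non-concentration estimates near cylindrical cones appear in \cite{Si93,Sz,ES}. They compare a minimal hypersurface with a model, and those of \cite{Sz,ES} need a strictly minimizing cone. Here we have to compare two unknown diffuse interfaces with each other, also when the cone is not strictly minimizing.

The problem is as follows. Let $N=n+1\ge 9$, $X=(x,y)\in\R^n\times\R$ and $r=|x|$; the line $r=0$ is called the axis. We denote by $\M$ the set of functions $u:\R^N\to(-1,1)$ such that
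\begin{gather}
\Delta u=W'(u),\qquad W(u)=\tfrac14(1-u^2)^2,\label{ac}\\
u_y>0,\qquad \lim_{y\to\pm\infty}u(x,y)=\pm1\quad\text{for every }x.\label{mono}
\end{gather}
By \cite{AAC} every $u\in\M$ is a \textit{minimizer}: it minimizes $\E(u)=\int\frac12|\nabla u|^2+W(u)$ under compactly supported perturbations.

We regard $\M$ as the attractor of the process of restricting a solution to smaller and smaller balls. In a suitable weighted norm each step of this process is a contraction up to a compact term. The dimension is then bounded by a covering argument from the theory of dissipative systems \cite{Lad}. A linear counterpart is the finite dimensionality of harmonic functions of polynomial growth \cite{CM}.

The main work is the weighted estimate. Two minimizing interfaces that cross can be improved by surgery, and the total gain is bounded by the cost of joining them along a large sphere. We bound this cost by an integral of their difference with the weight $r^{-n/2}$. Where the interfaces do not cross, their distance behaves like a positive Jacobi field, which is integrable with the weight $r^{-p}$ for $p<2-\gamma$, where $\gamma$ is the principal exponent of the cone. For $n=8$ the two bounds close if $\gamma<-2$. This holds for all cones except the quadratic ones, and those are treated by their strict minimality.

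\section{Properties of minimizers: Known results}

We write $u=g(z)$ with $g(t)=\tanh(t/\sqrt2)$. Modica's inequality \cite{Mo85} says that $|\nabla z|\le1$. A minimizer has energy at most $CR^n$ in every ball of radius $R$. We often use the following consequence of the mean value inequality: if $f\ge0$ and $\Delta f\ge f$ in $B_{2\rho}$, $\rho\ge1$, then
\begin{equation}
\sup_{B_\rho}f\le Ce^{-c\rho}\int_{B_{2\rho}}f.\label{decay}
\end{equation}
A \textit{minimizing set} is an open set $T$ that locally minimizes perimeter, and $d_T$ is the signed distance to $\partial T$, positive in $T$.

\begin{theorem}[\cite{Mo79,Mo89,CC,Sav,KW}]\label{AC}
Let $u_j$ be minimizers, $X_j\in\R^N$, $\ell_j\to\infty$.

(i) Along a subsequence $u_j(X_j+\ell_j\,\cdot)$ converges to $1$ in a minimizing set $T$ and to $-1$ outside it, in $L^1_{loc}$ and locally uniformly off $\partial T$.

(ii) If functions with values in $[-1,1]$ have energy $O(\ell_j^n)$ in $B_{2\ell_j}(X_j)$ and minimize it up to $o(\ell_j^n)$, then their limit set minimizes perimeter in $B_2$.

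(iii) In (i), near regular points of $\partial T$, the rescaled level sets $\{u_j=s\}$, $|s|\le0.95$, converge to $\partial T$ as $C^1$ graphs.

(iv) For a fixed minimizer $u$ the limit sets of $u(\ell_j\,\cdot)$, called its blow-downs, are nontrivial cones. If one of them is a half-space, then $u=g(e\cdot X+t)$ with $|e|=1$.
\end{theorem}

In the situation of (i) we also have
\begin{equation}
\ell_j^{-1}z_j(X_j+\ell_j\,\cdot)\to d_T\quad\text{locally uniformly.}\label{dist}
\end{equation}
Indeed, $|\nabla z_j|\le1$ gives the upper bound for $|z_j|$. The lower bound follows from a radial barrier, since $\Delta(1-|u_j|)\ge(2-o(1))(1-|u_j|)$ away from the interface.

\begin{theorem}[\cite{BG,Si87,Si89}]\label{MS}
Let $T,\tilde T\subset\R^N$ be minimizing sets.

(i) The regular part of $\partial T$ is connected. Hence, if $T=\tilde T$ near a point of $\partial T$, then $T=\tilde T$.

(ii) If $T\subset\tilde T$ and the boundaries meet, then $T=\tilde T$.

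(iii) If upward translations map $T$ into itself, then either $T$ is a vertical cylinder or $\partial T$ is smooth.
\end{theorem}

A \textit{regular cone} is a nonflat minimizing cone $K\subset\R^n$ whose boundary is smooth off the origin. Let $\lambda$ and $\varphi>0$ be the first eigenvalue and eigenfunction of $-\Delta-|\mathrm{II}|^2$ on the link of $\partial K$. Let $\gamma=\gamma(K)$ and $\gamma^-$ be the roots of $\gamma(\gamma+n-3)=\lambda$, so that
\[
\gamma^-\le-(n-3)/2\le\gamma .
\]
Then $r^\gamma\varphi$ and $r^{\gamma^-}\varphi$ are Jacobi fields, that is, solutions of $\Delta h+|\mathrm{II}|^2h=0$. The cone is strictly stable if $\gamma^-<\gamma$.

\begin{theorem}\label{cones}
Let $K$ be a regular cone.

(i) \cite{HS} A minimizing boundary in $\R^n$ lying on one side of $\partial K$ is $\partial K$ or a smooth leaf of the Hardt--Simon foliation.

(ii) \cite{HS,ES} Let $K$ be strictly stable and strictly minimizing. Near infinity the leaves are normal graphs over $\partial K$ of $(\tau+o(1))r^\gamma\varphi$, with distinct $\tau\ne0$, and each leaf carries a positive Jacobi field comparable to $r^\gamma$. A smooth complete embedded minimal hypersurface on one side of $\partial K\times\R$, whose density at infinity is less than twice that of the cone, is the product of a leaf with $\R$.

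(iii) Let $n=8$. All nonflat minimizing cones are regular and they form a compact family. One has $\gamma\le-2$, with equality only for quadratic cones \cite{Simons,Per}. The minimizing quadratic cones form finitely many $O(8)$-orbits, which are isolated in this family \cite{SS} (see also \cite{Cui}), and they are strictly stable and strictly minimizing \cite{HS,Lin}.
\end{theorem}

From now on $\C$ is a family of regular cones in $\R^n$, compact in the smooth topology of the links, that satisfies one of two hypotheses:

\smallskip
\noindent(H1) $\gamma(K)<2-n/2$ for all $K\in\C$;

\noindent(H2) $\C$ is the $O(n)$-orbit of a strictly stable, strictly minimizing cone.
\smallskip

\noindent We fix $p$ with $n/2<p<(n+1)/2$, and under (H1) we also require $p<2-\max_\C\gamma$. Constants depend only on $\C$ and $p$ unless stated otherwise.

\section{Behavior of a single solution at infinity}

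Let $\M(\C)$ be the set of $u\in\M$ all of whose blow-downs have the form $K\times\R$, $K\in\C$. For $\delta>0$ and integers $m\ge1/\delta$, $M\ge1$, let $\M_\delta(m,M)$ be the set of $u\in\M$ such that
\begin{gather}
\min_{K\in\C}\ \sup_{B_1}\big|\ell^{-1}z(\ell\,\cdot)-d_{K\times\R}\big|\le\delta\quad\text{for all }\ell\ge m,\label{class1}\\
\pm u\ge0.9\quad\text{for } r\le4m,\ \pm y\ge M.\label{class2}
\end{gather}
For every $\delta$ these countably many classes cover $\M(\C)$, by (\ref{dist}), (\ref{mono}) and Dini's theorem. We shall bound their dimensions independently of $m$ and $M$.

An \textit{admissible sequence} consists of $u_j\in\M_{\delta_j}(m_j,M_j)$ with $\delta_j\to0$, scales $\ell_j\ge m_j$, and centers $X_j$ on the axis. Let $\T$ be the family of minimizing sets, $\emptyset$ and $\R^N$ included, that are mapped into themselves by upward translations and that contain, or are contained in, some $K\times\R$ with $K\in\C$. It is compact, and invariant under dilations and vertical translations.

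\begin{lemma}\label{structure}
Limit sets of admissible sequences belong to $\T$. For $T\in\T$, either $T=K\times\R$ with $K\in\C$, or $\partial T$ is smooth and disjoint from the axis. In the second case, under (H2), $\partial T$ is empty or the product of a leaf with $\R$.
\end{lemma}

\begin{proof}
By (\ref{class1}) the limit set of $u_j(\ell_j\,\cdot)$ is some $K\times\R$. By monotonicity $u_j(X_j+\ell_j\,\cdot)$ lies on one side of this function, which proves the first claim. If $\partial T$ meets the axis, then $T=K\times\R$ by Theorem \ref{MS}(ii). Otherwise $\partial T$ is smooth by Theorems \ref{MS}(iii) and \ref{cones}(i). If $\partial T\ne\emptyset$, its tangent cone at infinity touches $\partial K\times\R$ from one side and so coincides with it. Thus Theorem \ref{cones}(ii) applies under (H2).
\end{proof}

\begin{lemma}\label{flat}
Let $\beta\in(0,1)$.

(i) In Theorem \ref{AC}(i) let $X_0$ be a regular point of $\partial T$ with inner normal $e$. There is $\kappa_0>0$ such that $|\nabla z_j-e|\le\beta$ in $X_j+\ell_jB_{\kappa_0}(X_0)$ for large $j$.

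(ii) There are $\kappa_0,\delta>0$ such that, if $u\in\M_\delta(m,M)$ vanishes at a point $X$ with $r\ge m$, then $|\nabla z-e|\le\beta$ in $B_{\kappa_0r}(X)$ for some unit vector $e$.
\end{lemma}

\begin{proof}
(i) By Theorem \ref{AC}(iii), limits of translates of $u_j$ centered in the layer $\{|u_j|\le0.9\}$ near $X_j+\ell_jX_0$ have planar level sets. They are therefore of the form $g(e'\cdot X+t)$, where $e'$ is the normal at the limiting position. So, in a ball of radius $\kappa_1\ell_j$, the function
\[
f=\partial_eu_j-(1-\beta^2/4)\,g'(z_j)
\]
is nonnegative on the layer. Modica's inequality shows that $g'(z_j)=(1-u_j^2)/\sqrt2$ is a subsolution of the linearized equation, whence $\Delta f\le W''(u_j)f$. Off the layer $W''\ge1$. By (\ref{decay}), the negative part of $f$ is at most $Ce^{-c\kappa_1\ell_j}$ in the ball of half the radius. In the ball of radius $\kappa_0\ell_j$ we have $g'(z_j)\ge e^{-2\kappa_0\ell_j}$ for large $j$. If $\kappa_0$ is small, it follows that $\partial_ez_j\ge1-\beta^2/2$ there. It remains to use $|\nabla z_j-e|^2\le2-2\partial_ez_j$.

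(ii) Otherwise take counterexamples with $\kappa_0,\delta\to0$ and zeros $(x_j,y_j)$, and rescale by $|x_j|$ about $(0,y_j)$. By Lemma \ref{structure} the zeros converge to a regular point, and (i) gives a contradiction.
\end{proof}

\section{Local estimates for the difference of two solutions}

For two minimizers $u,\tilde u$ we put $w=\tilde u-u$ and $\mu(O)=\int_O|w|$. Since $\Delta w=(u^2+u\tilde u+\tilde u^2-1)w$, we have $\Delta|w|\ge|w|$ wherever both functions are $\ge0.9$ or both are $\le-0.9$. The \textit{crossing energy} $\D(O)$ is the supremum of the amounts by which the energy of $\max(u,\tilde u)$ can be lowered by perturbations compactly supported in $O$. It is monotone in $O$ and superadditive on disjoint open sets.

Let $Q$ be a ball of large radius $\ell$, and let $Q^*=100Q$. We call $Q$ \textit{empty} if in $2Q$ both functions are $\ge0.9$ or both are $\le-0.9$. Then by (\ref{decay})
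\begin{equation}
\sup_Q|w|\le Ce^{-c\ell}\mu(Q^*).\label{empty}
\end{equation}
We call $Q$ \textit{$\beta$-close} if both zero sets meet $4Q$ and, for some unit vector $e$,
\[
|\nabla z-e|\le\beta,\qquad|\nabla\tilde z-e|\le\beta,\qquad|z-\tilde z|\le\beta\ell\qquad\text{in }Q^*.
\]

\subsection{Estimates for the displacement of level sets}

Let $Q$ be $\beta$-close, $\beta\le10^{-3}$. With the origin at its center, write $\{z=t\}$ as the graph of $\psi(\xi,t)$ over $\xi\in e^\perp$, and similarly for $\tilde z$. Both functions are defined in $\Omega_{50}$, where $\Omega_s=\{|\xi|<s\ell,\ |t|<s\ell\}$, and their gradients are within $2\beta$ of $(0,1)$. In these variables the energy is
\[
\int G(t)F(\nabla\psi)\,d\xi\,dt,\qquad G=(g')^2,\qquad F(\nabla\psi)=\frac{1+|\nabla_\xi\psi|^2+\psi_t^2}{2\psi_t},
\]
and $F$ is uniformly convex near $(0,1)$. Hence the displacement $\eta=\tilde\psi-\psi$ satisfies
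\begin{equation}
\operatorname{div}(G\mathsf{A}\nabla\eta)=0,\qquad\mathsf{A}=\int_0^1D^2F(\nabla\psi+s\nabla\eta)\,ds,\label{eta}
\end{equation}
with $\mathsf{A}$ uniformly elliptic. A bar will denote the mean over $I=(-30\ell,30\ell)$ with respect to $G\,dt$.

\begin{lemma}\label{local}
With $\mu^*=\mu(Q^*)$,
\begin{gather}
\int_{\Omega_{30}}G\,(\eta^2+\ell^2|\nabla\eta|^2)\le C\ell^{-n}(\mu^*)^2,\label{H1}\\
\int_{\Omega_{30}}g'|\eta-\bar\eta|\le C\ell^{-1/2}\mu^*,\qquad
\mu(Q)\le2\int_{|\xi|<30\ell}|\bar\eta|+C\ell^{-1/2}\mu^*.\label{mean}
\end{gather}
\end{lemma}

\begin{proof}
The measure of the region between the graphs of $u$ and $\tilde u$ can be computed either as $\int|w|\,dX$ or as $\int g'|\eta|\,d\xi\,dt$. In particular
\[
\mu(Q)\le\int_{\Omega_{30}}g'|\eta|\le\int_{\Omega_{50}}g'|\eta|\le\mu^*.
\]
The local boundedness estimate for (\ref{eta}) on unit balls gives $g'|\eta|\le C\mu^*$ in $\Omega_{40}$. Where $|z|\ge\ell/4$ both solutions are in the same phase. So (\ref{decay}) gives $|w|\le Ce^{-c\ell}\mu^*$ in $90Q\cap\{|z|\ge\ell/2\}$, and in the same way $g'|\eta|\le Ce^{-c\ell}\mu^*$ in $\Omega_{40}\cap\{|t|\ge\ell\}$.

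Let $B'_\rho\subset e^\perp$ be a ball with $\rho\ge1$ and $B'_{4\rho}\subset\{|\xi|<40\ell\}$. By the last bound, the Caccioppoli inequality takes the form
\begin{equation}
\int_{B'_\rho\times I}G|\nabla\eta|^2\le C\rho^{-2}\int_{B'_{2\rho}\times I}G\eta^2+Ce^{-c\ell}(\mu^*)^2.\label{cacc}
\end{equation}
The log-concave measure $G\,dt$ satisfies a Poincar\'e inequality on $I$ with a constant independent of $\ell$. Applying it to $\eta-\bar\eta$, and Nash's inequality to $\bar\eta$, we get for $1\le s\le\rho$
\begin{equation}
\int_{B'_\rho\times I}G\eta^2\le Cs^2\int_{B'_\rho\times I}G|\nabla\eta|^2+Cs^{-n}(\mu^*)^2.\label{nash}
\end{equation}
Let $\Theta$ be the supremum of $\rho^n\int_{B'_\rho\times I}G\eta^2$ over all balls with $B'_{4\rho}\subset\{|\xi|<40\ell\}$, and let $\eps>0$. For $\rho\le1/\eps$ this quantity is at most $C_\eps(\mu^*)^2$, because $G\eta^2\le C\mu^*g'|\eta|$. For larger $\rho$ take $s=\eps\rho$ in (\ref{nash}), use (\ref{cacc}), and cover $B'_{2\rho}$ by balls of radius $\rho/4$. This gives $\Theta\le C\eps^2\Theta+C_\eps(\mu^*)^2$. So $\Theta\le C(\mu^*)^2$, and with (\ref{cacc}) we obtain (\ref{H1}).

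The Cauchy--Schwarz and Poincar\'e inequalities bound the first integral in (\ref{mean}) by $C\ell^{(n+1)/2}\ell^{-(n+2)/2}\mu^*$. The second inequality follows since $\int g'=2$.
\end{proof}

\subsection{Linearization}

\begin{lemma}\label{limit}
Let $u_j,\tilde u_j$ have, for the same centers and scales, limit sets that coincide with $T$ in an open set $O$ in which $\partial T$ is smooth. Suppose that $\epsilon_j\to0$ and that the measures $\epsilon_j^{-1}|w_j(X_j+\ell_jX)|\,dX$ are locally bounded in $O$. Then a subsequence converges weakly in $O$ to the measure $|h|\,d\mathcal H^n$ on $\partial T$, where $h$ is a Jacobi field. If moreover $\D_j(X_j+\ell_jB)=o(\epsilon_j^2\ell_j^n)$ for all balls $B\Subset O$, then $|h|$ is a Jacobi field too.
\end{lemma}

\begin{proof}
By (\ref{empty}) the limit vanishes off $\partial T$. By (\ref{dist}) and Lemma \ref{flat}(i), a small ball about a point of $\partial T$ corresponds to close balls for large $j$. In it let $\partial T$ be the graph of $\psi_0$. We regard all functions as functions of $(\xi/\ell_j,t)$, keeping $\nabla$ for the original gradient of $\eta_j$ and $\psi_j$. By (\ref{H1}) and Rellich's theorem, along a subsequence, $\eta_j/(\epsilon_j\ell_j)$ converges in $L^2(G)$ to a function $f$ independent of $t$, and $\nabla\eta_j/\epsilon_j$ converges weakly to $(\nabla f,\omega)$ for some $\omega\in L^2(G)$. By (\ref{mean}) the limit measure is $2|f|\,d\xi$, carried by the graph. Lemma \ref{flat}(i) at each point of the graph shows that $\mathsf{A}_j$ converges pointwise to
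\[
\mathsf{A}_0=D^2F\big(\nabla\psi_0,\sqrt{1+|\nabla\psi_0|^2}\big).
\]

We test (\ref{eta}) with $\phi=\ell_j\phi_0(\xi/\ell_j)\chi(t/\ell_j)+\phi_1(\xi/\ell_j,t)$, where $\phi_0,\phi_1,\chi$ are smooth with compact support and $\chi=1$ near $0$. The term $\phi_1$ shows that $G$ times the last component of $\mathsf{A}_0(\nabla f,\omega)$ is independent of $t$. This component lies in $L^2(G)$, so it vanishes. The term $\phi_0$ then gives $\operatorname{div}(\mathsf{S}\nabla f)=0$, where $\mathsf{S}$ is the Schur complement of the last entry of $\mathsf{A}_0$. Since $\min_\tau F(v,\tau)=\sqrt{1+|v|^2}$ is attained at $\tau=\sqrt{1+|v|^2}$, the matrix $\mathsf{S}$ is the Hessian of the area integrand at $\nabla\psi_0$. So $f$ solves the linearized minimal surface equation, and $h=-2f/\sqrt{1+|\nabla\psi_0|^2}$ is a Jacobi field. It is the density of the limit of the signed measures, so the local definitions agree.

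The level sets of $\max(u_j,\tilde u_j)$ are given by $\psi_j+\eta_j'$, where $\eta_j'=\min(\eta_j,0)$. Perturbing this function by $s\phi$ and optimizing in $s$, we find
\[
\Big|\int G\,DF(\nabla\psi_j+\nabla\eta_j')\cdot\nabla\phi\Big|\le C_\phi(\ell_j^n\D_j)^{1/2}=o(\epsilon_j\ell_j^n).
\]
Subtracting the equation for $\psi_j$ gives $\int G\mathsf{A}_j\nabla\eta_j'\cdot\nabla\phi=o(\epsilon_j\ell_j^n)$. The preceding argument now shows that $\min(f,0)$ solves the same equation as $f$. Hence so does $|f|$.
\end{proof}

For a pair $u,\tilde u\in\M_\delta(m,M)$ we put $\hat r=\max(r,m)$.

\begin{lemma}\label{three}
Given $\beta\le10^{-3}$, there are $\kappa\le10^{-3}$ and $c,\delta>0$ with the following property. If $u,\tilde u\in\M_\delta(m,M)$ and $|X|\ge10(m+M)$, then the ball $Q$ with center $X$ and radius $\ell=\kappa\hat r(X)$ is empty, or $\beta$-close, or \textit{large} in the sense that $\mu(Q^*)\ge c\ell^N$.
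\end{lemma}

\begin{proof}
If $r(X)\le3m$, the ball is empty by (\ref{class2}). Otherwise let $\kappa\le\kappa_0/200$, with $\kappa_0$ given by Lemma \ref{flat}(ii) for $\beta/4$. Take counterexamples with $c,\delta\to0$, rescaled by $r(X)$. Their limit sets $T,\tilde T$ agree in $Q^*$. If $\partial T$ misses $3Q$, the balls are eventually empty. If not, $T=\tilde T$ by Theorem \ref{MS}(i). Then both zero sets meet $4Q$, and $z-\tilde z=o(\ell)$ by (\ref{dist}). The two directions given by Lemma \ref{flat}(ii) therefore differ by at most $\beta/2+o(1)$, and the balls are eventually $\beta$-close.
\end{proof}

\section{A priori estimates in weighted norms}

In this section $u,\tilde u\in\M_\delta(m,M)$ and $A_R=B_{2R}\setminus B_R$. We measure the difference by
\[
a_k=R^{-N}\int_{A_R}(R/\hat r)^p\,|w|,\qquad R=2^k.
\]
Since $p<n$, we always have $a_k\le C$.

\subsection{Estimate for the crossing energy}

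\begin{proposition}\label{cross}
If $\delta$ is small and $R\ge10(m+M)$, then
\[
\D(B_R)^{1/2}\le CR^{-1}\int_{A_R}\hat r^{-n/2}|w|.
\]
\end{proposition}

\begin{proof}
Take a Vitali cover of $A_R$ by the balls of Lemma \ref{three}. It splits into a number of families, depending only on $N$, in each of which the balls $Q^*$ are disjoint. Fix $s\in[5R/4,7R/4]$ and let $\mathcal Q_s$ consist of the balls that meet the shell $\Sigma=\{\big||X|-s\big|<1\}$. For them $Q^*\subset A_R$. We modify $u$ and $\tilde u$ inside $A_R$ so that they agree on $\partial B_s$.

First consider a close ball $Q\in\mathcal Q_s$. Take a cutoff $0\le\chi\le1$, equal to $1$ in $\Omega_{10}$ and supported in $\Omega_{20}$, with $|\nabla\chi|^2\le C\ell^{-2}\chi$. Replace $\psi$ and $\tilde\psi$ by $\psi+\chi\eta/2$ and $\tilde\psi-\chi\eta/2$. The new functions agree in $Q$ and lie between the old ones. The sum of the gradients is unchanged, and their difference $\nabla\eta$ becomes $(1-\chi)\nabla\eta-\eta\nabla\chi$. By uniform convexity, $F(\nabla\psi)+F(\nabla\tilde\psi)$ increases by at most
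\[
-c\chi|\nabla\eta|^2+C|\nabla\eta||\eta\nabla\chi|+C|\eta\nabla\chi|^2\le C\ell^{-2}\eta^2 .
\]
By (\ref{H1}) the total energy increases by at most $C\ell^{-n-2}\mu(Q^*)^2$.

We do this in all close balls of $\mathcal Q_s$, one family after another. Each round multiplies $\beta$ in the gradient conditions by at most a dimensional constant. We fix $\beta$ so small that these conditions hold with $10^{-3}$ throughout. In each round the new functions lie between the old ones. Hence $|w|$ and all displacements $|\eta|$ do not increase, and the bound on the cost remains valid with the original $\mu$.

Next, in $\Sigma$ we keep the sum of the two functions and multiply their remaining difference $w'$ by $\zeta=|\sin(\pi(|X|-s)/2)|$. Since $|\nabla\zeta|^2\le C(1-\zeta^2)$, we have $|\nabla(\zeta w')|^2\le|\nabla w'|^2+Cw'^2$. So this step costs at most $C\int_\Sigma w'^2$. Close balls contribute nothing to this integral, empty balls are covered by (\ref{empty}), and a large ball contributes at most $C\ell^n\le C\ell^{-n-2}\mu(Q^*)^2$.

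Now the two functions agree on $\partial B_s$. Inside $B_s$ we replace them by their maximum and minimum, which leaves the total energy unchanged. The first function equals $\max(u,\tilde u)$ in $B_R$, where its energy can be lowered by any amount less than $\D(B_R)$. The resulting functions are competitors for the minimizers $u$ and $\tilde u$. Hence $\D(B_R)$ does not exceed the total cost, and
\[
\D(B_R)^{1/2}\le C\sum_{Q\in\mathcal Q_s}\ell_Q^{-n/2-1}\mu(Q^*).
\]
Each $Q$ belongs to $\mathcal Q_s$ for $s$ in an interval of length at most $C\ell_Q$. Averaging over $s$ completes the proof.
\end{proof}

\subsection{Estimates for interfaces that do not cross}

A \textit{gap} in an open set $O$ is a measure on $O\cap\{r>0\}$ of one of two kinds. The first kind is $h\,d\mathcal H^n$ on $\partial T$, where $T\in\T$ and $h\ge0$ is a Jacobi field; here we put $\tilde T=T$. The second kind is Lebesgue measure on $T\triangle\tilde T$, where $T,\tilde T\in\T$ and $T\cup\tilde T$ minimizes perimeter in $O$.

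Suppose that $\nu_j$ are gaps in balls exhausting $\R^N$ and that $T_j,\tilde T_j$ have a common limit $T$. Off the axis the boundaries converge smoothly, and they cannot cross. So the density of $\nu_j$, or the distance between the boundaries, is a nonnegative solution of a linear equation that converges to the Jacobi equation. Since $\partial T\cap\{r>0\}$ is connected, Harnack's inequality holds on its compact subsets, uniformly for large $j$.

\begin{lemma}\label{gap}
Assume (H1). For every $\eps>0$ there is $\theta\in(0,1/4)$ such that every gap $\nu$ in $B_2$ satisfies
\[
\nu(\bar B_1\cap\{\theta\le r\le2\theta\})\le\eps\,\theta^p\,\nu(B_2).
\]
\end{lemma}

\begin{proof}
Fix $p'$ with $p<p'<2-\max_\C\gamma$; note that $p'<n$. A \textit{cell} of size $\ell$ is a set $P=\{\ell\le r<2\ell\}\times J$, where $J$ is a dyadic interval of length $\ell$. Its center is the midpoint of $J$ on the axis. Let $P^{(i)}=\{2^{-i}\ell\le r<2^{1-i}\ell\}\times J$.

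\textit{Step 1.} Let $h>0$ be a Jacobi field on $\partial K\times\R$, $K\in\C$, and let $\ell=1$, $J=[0,1)$. Denote by $H(r)$ the integral of $h\varphi\cos(\pi y/4)$ over the link and over $|y|<2$. Integrating by parts in $y$ and dropping the boundary terms, which have a favorable sign, we get
\[
H''+(n-2)r^{-1}H'-\lambda r^{-2}H\le H .
\]
The corresponding equation has a solution $H_0$ comparable to $r^\gamma$ on $(0,1]$, and $r^{n-2}H_0^2(H/H_0)'$ is nonincreasing. By Harnack's inequality and the gradient estimate, $H(1)+|H'(1)|\le C\nu(P)$. Integrating from $r$ to $1$ gives $H(r)\le C\nu(P)\,r^{3-n-\gamma}\log(2/r)$. Thus
\[
\nu(P^{(i)})\le C\,i\,2^{-i(2-\gamma)}\nu(P).
\]
We fix $i$ so large that this factor is at most $\frac12 2^{-ip'}$ for all $K\in\C$. The $2^i$ cells that form $P^{(i)}$ are called the children of $P$.

\textit{Step 2.} Call $P$ \textit{conical} if, for some $K\in\C$, both $d_T$ and $d_{\tilde T}$ are within $\ell/L$ of $d_{K\times\R}$ in the ball of radius $L\ell$ about its center. If $L$ is large, every gap in that ball satisfies
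\begin{equation}
\nu(P^{(i)})\le2^{-ip'}\nu(P)\qquad\text{for conical }P.\label{con}
\end{equation}
Otherwise, letting $L\to\infty$ and normalizing, we would obtain a positive Jacobi field that contradicts Step 1. We fix such an $L$, also so large that both boundaries meet the interior of every conical cell.

\textit{Step 3.} There are $L'\ge L$ and $C$ such that, for a nonconical child $P'$ of a conical cell $P$, and for a gap in the ball of radius $L'\ell$ about the center of $P$,
\begin{equation}
\nu(P'^{(k)})\le C2^{-kn}\nu(P)\qquad\text{for all }k\ge0.\label{stop}
\end{equation}
Indeed, take counterexamples with $\ell=1$ and $L',C\to\infty$, with limit sets $T,\tilde T$. If $T\ne\tilde T$, they differ in $P$ by Theorem \ref{MS}(i). Then $\nu(P)$ is bounded below, and (\ref{stop}) follows from $|P'^{(k)}|\le C2^{-kn}$. If $T=\tilde T$, this set is not of the form $K\times\R$, because $P'$ is nonconical. By Lemma \ref{structure}, $\partial T$ avoids the axis. Then the left side of (\ref{stop}) vanishes for large $k$, and for bounded $k$ we use Harnack's inequality. Both cases are contradictory.

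\textit{Step 4.} Fix a dyadic $\ell_0\le1/(4L')$ and start from the cells of size $\ell_0$ over $|y|\le3/2$. For a nonconical starting cell, (\ref{stop}) holds with $\nu(B_2)$ on the right, by the same two cases; here Harnack's inequality is not needed. We pass to children as long as the cells are conical. By (\ref{con}) the cells reached after $j$ steps have total mass at most $2^{-jip'}\nu(B_2)$. For $\theta=2^{-ki}\ell_0$, adding the parts that lie below the cells at which we stopped, we find that the left side in the lemma is at most
\[
C\sum_{j=0}^k2^{-(k-j)in}2^{-jip'}\nu(B_2)\le C\theta^{p'}\nu(B_2).
\]
Since $p'>p$, it remains to take $k$ large.
\end{proof}

\subsection{Estimates for the difference: Contribution from the axis}

\begin{proposition}\label{axis}
For every $\eps>0$ there are $\delta$ and $C_\eps$ such that, for $u,\tilde u\in\M_\delta(m,M)$ and $R=2^k\ge C_\eps(m+M)$,
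\[
a_k\le\eps\sum_{j=k-1}^{k+2}a_j+C_\eps R^{-N}\mu\big(B_{8R}\cap\{r\ge R/C_\eps\}\big).
\]
\end{proposition}

In both parts of the proof $A^*=B_{4R}\setminus B_{R/2}$. We use the elementary fact that, for $0\le s<p$, one has $(R/\hat r)^s\le\eps(R/\hat r)^p$ where $r\le R/C_\eps$, if $C_\eps$ is large.
\medskip

\begin{proof}[Proof under (H1)]
Let $\theta$ be given by Lemma \ref{gap}. There are $\delta$ and $C'$, depending on $\eps$, such that for all $\ell\ge m$ and all $Y$ on the axis
\begin{equation}
\begin{split}
\mu\big(B_\ell(Y)\cap\{\theta\ell\le r\le2\theta\ell\}\big)\le{}&2\eps\theta^p\mu(B_{2\ell}(Y))\\
&+C'\ell^{(n+2)/2}\D(B_{2\ell}(Y))^{1/2}.
\end{split}\label{onestep}
\end{equation}
Indeed, take counterexamples with $\delta\to0$ and $C'\to\infty$, and put $\epsilon_j=\ell_j^{-N}\mu(B_{2\ell_j}(Y_j))$. Then $\D_j=o(\epsilon_j^2\ell_j^n)$. In $B_2\cap\{r>0\}$ the normalized measures converge to a multiple of a gap, of mass at most one. This follows from Lemma \ref{limit} if $\epsilon_j\to0$, and from Theorem \ref{AC}(ii) applied to $\max(u_j,\tilde u_j)$ otherwise. The limit gives mass at least $2\eps\theta^p$ to the compact set in Lemma \ref{gap}, a contradiction.

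Let $m\le\rho\le\theta R/10$ and $\ell=\rho/\theta$. Cover $A_R\cap\{\rho\le r\le2\rho\}$ by at most $CR/\ell$ balls $B_\ell(Y)$ whose doubles lie in $A^*$ and form a bounded number of disjoint families. By (\ref{onestep}), the Cauchy--Schwarz inequality and superadditivity,
\[
\begin{split}
\rho^{-p}\mu(A_R\cap\{\rho\le r\le2\rho\})\le{}&C\eps\ell^{-p}\mu(A^*\cap\{r\le2\ell\})\\
&+C_\eps\ell^{(n+1)/2-p}R^{1/2}\D(B_{4R})^{1/2}.
\end{split}
\]
We sum over $\rho=m,2m,4m,\dots$ Both sums on the right are geometric, because $0<p<(n+1)/2$. In $A^*\cap\{r\le4m\}$ we have $\Delta|w|\ge|w|$ by (\ref{class2}). Testing with a cutoff gives
\[
\mu(A_R\cap\{r\le m\})\le Cm^{-2}\mu(A^*\cap\{r\le2m\}),
\]
where $m^{-2}\le\delta^2\le\eps$. Altogether, using Proposition \ref{cross},
\[
\int_{A_R\cap\{r\le\theta R/10\}}(R/\hat r)^p|w|\le C\eps\int_{A^*}(R/\hat r)^p|w|+C_\eps\int_{A_{4R}}(R/\hat r)^{n/2}|w|.
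\]
Since $n/2<p$, the assertion follows after changing $\eps$ and $C_\eps$.
\end{proof}

\begin{proof}[Proof under (H2)]
Let $w\not\equiv0$ and $\sigma=(n+3)/2$. For $Y\in A^*$ on the axis let $d(Y)$ be its distance to $\partial A^*$. We maximize
\[
(d(Y)/\ell)^\sigma\,\mu(B_\ell(Y))\qquad\text{over }m\le\ell\le d(Y),
\]
and claim that $d(Y)/\ell\le C$ at the maximum if $\delta$ is small. If not, we have admissible sequences with $d(Y_j)/\ell_j\to\infty$ and limit sets $T,\tilde T$. Normalize by $\mu(B_{\ell_j}(Y_j))$. The limit measure $\nu$ satisfies $\nu(\bar B_1)\ge1$, and $\nu(B_s(Y))\le s^\sigma$ for all $Y$ on the axis and all $s>s_0=\lim m_j/\ell_j$.

If $T\ne\tilde T$, then $\nu$ is a positive multiple of Lebesgue measure on $T\triangle\tilde T$. By Lemma \ref{structure} and Theorem \ref{cones}(ii), $\nu(B_s)\ge cs^{n+\gamma}$ for large $s$, with $c>0$ depending on the pair. This is impossible since $n+\gamma>\sigma$.

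Let $T=\tilde T$. If $s_0=0$, the axis is $\nu$-null because $\sigma>1$. If $s_0>0$, then $\partial T\subset\{r\ge4s_0\}$ by (\ref{class2}). In both cases Lemma \ref{limit} gives $\nu=|h|\,d\mathcal H^n$ with a Jacobi field $h\not\equiv0$, and $|h|\le Cr^{-(n-3)/2}$ by interior estimates. Here $\partial T=S\times\R$. If $S$ is a leaf, let $h_0$ be its positive Jacobi field comparable to $r^\gamma$. If $S$ is the cone, let $h_0=(r^\gamma+r^{\gamma^-})\varphi$. Then $h/h_0\to0$ at the ends of $S$, uniformly in $y$. A limit of vertical translates of $h/h_0$ therefore attains a nonzero extremum, contrary to the strong maximum principle. The claim is proved.

It follows that $\mu(B_\ell(Y))\le C(\ell/d(Y))^\sigma\mu(A^*)$ for all admitted $Y$ and $\ell$. By covering,
\[
\mu(A_R\cap\{r\le\rho\})\le C(\rho/R)^{(n+1)/2}\mu(A^*),\qquad m\le\rho\le R.
\]
Since $p<(n+1)/2$, this gives $a_k\le CR^{-N}\mu(A^*)$, and the assertion follows.
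\end{proof}

\subsection{Estimates for the difference: Contribution from the interior}

We now show that small scales are controlled by large ones. Let $q>N$ be a large constant, specified in the next proof. Let $k_0$ be the least integer with $2^{k_0}\ge C_\eps(m+M)$ for $\eps=2^{-q-3}$. From now on the integral defining $a_{k_0}$ is taken over the whole ball $B_{2^{k_0+1}}$. We put
\[
\|w\|_k=\max_{k_0\le j\le k}2^{q(j-k)}a_j .
\]

\begin{proposition}\label{inner}
There are $q,J,\delta$ such that $\|w\|_k\le\max_{k-J\le j\le k}a_j$ for all $u,\tilde u\in\M_\delta(m,M)$ and all $k\ge k_1(m,M)$.
\end{proposition}

\begin{proof}
Let $w\not\equiv0$, and let the maximum in $\|w\|_k$ be attained at $j$.

\textit{Case 1: $j>k_0$.} Suppose that $k-j\to\infty$ along a sequence with $\delta\to0$, and let $R=2^j$. We have $a_{j+i}\le2^{-qi}a_j$ for $k_0\le j+i\le k$. The limit sets at scale $R$ about the origin are cylinders over cones. They coincide because $a_{j+i}\le C2^{-qi}$, and so $a_j\to0$. Proposition \ref{axis} with $\eps=2^{-q-3}$ gives $a_j\le CR^{-N}\mu(B_{8R}\cap\{r\ge R/C\})$. Proposition \ref{cross} gives
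\[
\D(B_{2^iR})^{1/2}\le C\,2^{i(n/2-q)}R^{n/2}a_j,\qquad0\le i\le k-j.
\]
As $\D$ is monotone, $\D(B_{sR})=o(a_j^2R^n)$ for every $s$. By Lemma \ref{limit} we obtain a positive Jacobi field on some $\partial K\times\R$ whose integral over $A_{2^i}$ is at most $C2^{i(N-q)}$. If $q$ is large, this contradicts the scale-invariant Harnack inequality. So $k-j\le J$ for suitable $J$ and $\delta$, independent of $m$ and $M$.

\textit{Case 2: $j=k_0$.} Fix $\delta,m,M$, and suppose that this case occurs with $k\to\infty$. Along a subsequence the solutions converge locally smoothly to minimizers $u,\tilde u$, and $w/a_{k_0}$ converges to a function $w_\infty\not\equiv0$ with $\int_{A_R}|w_\infty|=O(R^{N-q})$. By local estimates $w_\infty$ tends to zero at infinity and lies in $L^2$.

If $u\ne\tilde u$, the last two steps in the proof of Proposition \ref{cross} bound $\D(B_R)$ by $C\int_\Sigma(\tilde u-u)^2$ for arbitrarily distant shells $\Sigma$. Thus $\max(u,\tilde u)$ is a solution, and the two functions are strictly ordered by the strong maximum principle. If $u=\tilde u$, then $w_\infty$ solves the linearized equation. Also $u_y>0$ by (\ref{class2}) and the strong maximum principle. The equation $\operatorname{div}(u_y^2\nabla(w_\infty/u_y))=0$ and $w_\infty\in L^2$ imply that $w_\infty/u_y$ is constant \cite{BCN}. In this case we redefine $\tilde u(x,y)=u(x,y+1)$. Either way we have an ordered pair, say with $w=\tilde u-u>0$, such that
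\begin{equation}
\int_{A_R}w=O(R^{N-q}).\label{fast}
\end{equation}

Lemma \ref{flat}(ii) and (\ref{class1}) pass to the limit. Therefore, as in Lemma \ref{three}, distant balls of radius $\ell=\kappa r$ centered on $\{u=0,\ |y|\le r\}$ are close for this pair. If $\delta$ is small compared with $\kappa$, then (\ref{class1}) lets us move outward along the cones in a chain of such balls. Each has its center in the preceding one, and $|X|$ grows at each step by a factor of at least $1+\kappa/4$.

In each ball $\eta$ does not vanish. Testing (\ref{eta}) with $\chi^2/\eta$ gives $\int_{\Omega_{10}}G|\nabla\log|\eta||^2\le C\ell^{n-2}$. On the layer $\{|z|<1\}$ the functions $w$ and $|\eta|$ are comparable, because $w$ is small. By Poincar\'e's inequality, the mean of $\log w$ over the part of the layer in a ball changes by at most $C$ at each step. Jensen's inequality then gives $\int_Qw\ge c'|X|^{-q_0}$ along the chain, where $c'>0$ depends on the pair but $q_0$ depends only on $N$ and $\kappa$. This contradicts (\ref{fast}) if $q>N+q_0$.
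\end{proof}

\section{Dimension of the solution set}

We combine Proposition \ref{inner} with Proposition \ref{axis} for a second, smaller value of $\eps$, which depends only on $q$ and $J$. This fixes $\delta$ and gives a constant $C_*$ such that
\begin{equation}
\|w\|_k\le\tfrac14\|w\|_{k+3}+C_*R^{-N}\mu(Z_R),\qquad Z_R=B_{8R}\cap\{r\ge R/C_*\},\label{squeeze}
\end{equation}
for all pairs in $\M_\delta(m,M)$ and $R=2^k$ with $k\ge k_2(m,M)$. Only the threshold $k_2$ depends on $m$ and $M$.

\begin{proposition}\label{cover}
There is an integer $N_*$, independent of $m$ and $M$, with the following property. For $k\ge k_3(m,M)$, every set $\mathcal S\subset\M_\delta(m,M)$ of $\|\cdot\|_{k+3}$-diameter at most $b$ is a union of $N_*$ sets of $\|\cdot\|_k$-diameter at most $b/2$.
\end{proposition}

\begin{proof}
By (\ref{squeeze}) it suffices to divide $\mathcal S$ into a bounded number of parts in which $R^{-N}\mu(Z_R)\le b/(4C_*)$ for all pairs. Cover $Z_R$ by a bounded number of the balls of Lemma \ref{three}. For each of them $\mu(Q^*)\le Cb\ell^N$ for all pairs in $\mathcal S$. So none is large if $b$ is less than a constant $b_0$.

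The functions $u(R\,\cdot)$, $u\in\M$, $R\ge1$, form a precompact subset of $L^1(B_8)$, because the energy bounds the total variation of $\int_0^u\sqrt{2W}$. This settles the case $b\ge b_0$.

If $b<b_0$, fix $u_0\in\mathcal S$ and divide $\mathcal S$ according to which balls are empty and which are close for the pair $(u_0,u)$. Within one part, each ball is either empty for all pairs or $3\beta$-close for all pairs with a common direction. By (\ref{empty}) and (\ref{mean}), $R^{-N}\mu(Z_R)$ is then at most
\[
2R^{-N}\sum_{Q\text{ close}}\int|\bar\eta|+CR^{-1/2}b .
\]
The last term is negligible for large $k$. Each solution has its own function $\ell^{-1}\bar\psi(\ell\,\cdot)$ in each close ball, and by (\ref{H1}) these functions form a set of $H^1$-diameter at most $Cb$. Rellich's theorem gives the required subdivision.
\end{proof}

\begin{theorem}\label{general}
Let $\C$ satisfy (H1) or (H2). There is $d<\infty$ such that $\M(\C)$ is a countable union of sets that have upper box dimension at most $d$ in every space $C^s(\bar B_\rho)$.
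\end{theorem}

\begin{proof}
Fix $k\ge k_3$ with $2^k\ge2\rho$. For every $i$ the class $\M_\delta(m,M)$ has $\|\cdot\|_{k+3i}$-diameter at most $C$. Applying Proposition \ref{cover} $i$ times, we cover it by $N_*^i$ sets of $\|\cdot\|_k$-diameter at most $C2^{-i}$. By elliptic estimates, $\|w\|_k$ controls the $C^s(\bar B_\rho)$-norm of $w$ up to a constant independent of $i$. So we may take $d=\log_2N_*$.
\end{proof}

\begin{remark}
A regular cone that is not strictly stable has $\gamma=-(n-3)/2<2-n/2$. Thus Theorem \ref{general} applies, in every dimension, to the orbit of every regular strictly minimizing cone.
\end{remark}

In dimension nine no hypothesis on the cones is needed. Solutions are analytic, so each $C^s(\bar B_\rho)$-norm defines a metric on $\M$.

\begin{theorem}\label{main}
There is an absolute constant $d$ such that the set of all solutions of (\ref{ac})--(\ref{mono}) in $\R^9$ has Hausdorff dimension at most $d$ in every $C^s(\bar B_\rho)$. If $L>2d$ is an integer, then for almost every $(X_1,\dots,X_L)\in(\R^9)^L$ any two solutions that agree at $X_1,\dots,X_L$ are identical.
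\end{theorem}

\begin{proof}
The one-dimensional solutions form a smooth nine-parameter family. For any other solution, Theorems \ref{AC}(iv) and \ref{MS}(iii) show that every blow-down is $K\times\R$ with a nonflat minimizing cone $K\subset\R^8$. By Theorem \ref{cones}(iii) these cones fall into finitely many disjoint compact families. The quadratic orbits satisfy (H2), and the family of all remaining cones satisfies (H1). The blow-downs of $u$ form a connected set, being the limit set of the precompact curve $\ell\mapsto u(\ell\,\cdot)$. So $u\in\M(\C)$ for one of these families, and Theorem \ref{general} gives the first assertion.

For the second we adapt an argument of \cite{FR}. Let $w\not\equiv0$ be the difference of two solutions, and let $w(X_i)=0$ for all $i$. By analyticity, for each $i$ some derivative $f_i=\partial^{\alpha_i}w$ satisfies $f_i(X_i)=0$ and $\nabla f_i(X_i)\ne0$. Up to countably many choices we may fix the multi-indices, a ball containing the points, a bound $|\nabla f_i(X_i)|\ge2c_0$, and the two sets of box dimension at most $d$ that contain the solutions. The differences then have an $\eps$-net in $C^s$, $s=2+\max|\alpha_i|$, with at most $\eps^{-2d-o(1)}$ elements. For the derivatives $f_i$ of the nearest element, $X_i$ lies in $\{|f_i|\le\eps,\ |\nabla f_i|\ge c_0\}$, a set of measure $O(\eps)$. So the exceptional $L$-tuples have outer measure at most $\eps^{L-2d-o(1)}$, which tends to zero.
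\end{proof}

Theorem \ref{main} is not a classification, and since several constants come from compactness, it gives no numerical value of $d$. The limit condition in (\ref{mono}) enters through minimality and through (\ref{class2}), and we do not treat monotone solutions without it. In higher dimensions the cone $K$ may be singular away from its vertex, and our argument does not cover that case.

\end{document}
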